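\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,bbm}

\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\BMOA}{BMOA}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{{\lvert#1\rvert}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\wt}{\widetilde}
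\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbbm{1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}

\begin{document}

\title[Singularities of the cubic Szeg\H{o} flow]
{Propagation of singularities for the cubic Szeg\H{o} equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the flow of the cubic Szeg\H{o} equation on the Hardy class preserves the
smooth and the analytic singular support. We also determine the evolution of a jump type
singularity. At every non-zero time, the singularity $\log\frac1{1-z}$ is replaced by a spiral
whose modulus grows like the cube root of the logarithm. Up to a bounded error, the solution near
the jump is given by a universal profile of Painlev\'e~III type.
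\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec.a}

\subsection{Overview}
Let $\calH^p\subset L^p(\bbT)$ be the Hardy classes, identified with classes of holomorphic
functions in the unit disk $\bbD$, and let $P$ be the Szeg\H{o} projection. The
\emph{cubic Szeg\H{o} equation}
\begin{equation}
i\partial_tu=P(\abs{u}^2u),\quad u(0)=u_0,
\label{a1}
\end{equation}
is a completely integrable equation without dispersion, whose Lax operator is a Hankel operator
\cite{GG1}. In \cite{GP1}, G\'erard and Pushnitski singled out the propagation of singularities
as a central goal of its study. In particular, they asked what happens to an initial condition
with a jump type singularity. The model example is $u_0(z)=-z^{-1}\log(1-z)$, whose Hankel matrix
is the Hilbert matrix. Their inverse spectral theory for non-compact Hankel operators with
finitely many singular values was intended as a first step towards this question.

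In this paper we answer the question. Our results are as follows.
\begin{itemize}
\item
Singularities are never created, destroyed or moved. This holds for all $u_0\in\calH^2$.
\item
The nature of a jump type singularity changes instantly. In the model example, for each $t>0$,
with $\ell=\log(1/\abs{1-z})$ and an explicit phase $\vartheta$,
$$
u(t,z)=i\Bigl(\frac{\ell}{4t}\Bigr)^{1/3}e^{i\vartheta(t,\ell)}+O(1),\quad z\to1.
$$
\item
This behaviour is universal: it depends on $u_0$ only through the size of the jump.
We also describe the transition as $t\to0$ and the asymptotics of the Fourier coefficients.
\end{itemize}

\subsection{Hankel operators and the flow}
For $u\in\calH^2$, let $H_uf=P(u\overline f)$ be the anti-linear Hankel operator, defined on all
$f\in\calH^2$ with $P(u\overline f)\in\calH^2$. It is bounded if and only if $u\in\BMOA$, i.e.
$u=P\varphi$ with $\varphi\in L^\infty$; see \cite{Peller}. We write $S$ for the shift operator,
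$\1$ for the constant function one, $T_a f=P(af)$ for the Toeplitz operator, and
$K_u=H_{S^*u}$. We will use the following known facts.

\begin{proposition}\label{prp.a}
\begin{enumerate}[\rm (i)]
\item \cite{GG1}
For smooth $u_0\in\calH^2$, equation \eqref{a1} has a unique global smooth solution. Along it,
$\norm{H_u}$ is constant and $\frac{d}{dt}H_u^2=-i[T_{\abs{u}^2},H_u^2]$.
\item \cite{GP2}
For $u\in\calH^2$, the operator $H_u$ is closed, and $H_u^2$ is the self-adjoint operator of the
quadratic form $\norm{H_uf}^2$. The domain $\Dom H_u=\Dom K_u$ is invariant under $S$, and
\begin{equation}
K_u=H_uS,\qquad K_u^2=H_u^2-(\cdot,u)u.
\label{a2}
\end{equation}
\item \cite{GG2,GP2}
For each $t$, the map $u_0\mapsto u(t)$ extends continuously to $\calH^2$. With $H=H_{u_0}$ and
$K=K_{u_0}$, it is given for $z\in\bbD$ by
\begin{equation}
u(t,z)=\bigl((I-z\Sigma)^{-1}e^{-itH^2}u_0,\1\bigr),\quad \Sigma=e^{-itH^2}e^{itK^2}S^*.
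\label{a3}
\end{equation}
\end{enumerate}
\end{proposition}

Throughout the paper, $u(t)$ is the solution given by this flow. For $u_0\in\BMOA$ it is the
solution constructed in \cite{GK}.

\subsection{First main result: the singular support}

\begin{theorem}\label{thm.1}
Let $u_0\in\calH^2$, and let $J\subset\bbT$ be an open arc. Suppose that on $J$ the function $u_0$
is real analytic, or of class $C^\infty$, or of class $C^r$ with a non-integer $r>1/2$. Then for
every $t\in\bbR$ the function $u(t)$ belongs to the same class on $J$.
\end{theorem}

Since the flow is a group, each of the corresponding singular supports of $u(t)$ is independent
of $t$.

\subsection{Jumps and the universal profile}
We say that $u_0$ has a \emph{jump of size $\kappa\not=0$ at $\zeta\in\bbT$} if $u_0=P\varphi$,
where $\varphi\in L^\infty$ is H\"older continuous on each side of $\zeta$, up to $\zeta$, and
$$
\varphi(\zeta e^{+i0})-\varphi(\zeta e^{-i0})=2\pi i\kappa.
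$$
Then $u_0(z)=\kappa\log\frac1{1-\overline\zeta z}+O(1)$ near $\zeta$. Away from $\zeta$, nothing
is assumed about $\varphi$ except boundedness. Put
\begin{equation}
\vartheta(t,L)=\theta_0-3\Bigl(\frac{tL^2}2\Bigr)^{1/3}-\frac{5\pi^2}6t,
\qquad \theta_0=\frac{\log2\cdot\log(2+\sqrt3)}{\pi}.
\label{a4}
\end{equation}

\begin{proposition}\label{prp.b}
There is a unique real analytic function $\Phi:\bbR\to\bbC$ such that
\begin{equation}
i(\Phi+2\tau\Phi')'=2\abs{\Phi}^2(\Phi+2\tau\Phi'),\qquad \Phi(0)=1.
\label{a5}
\end{equation}
It satisfies $\Phi(-\tau)=\overline{\Phi(\tau)}$ and
\begin{equation}
\Phi(\tau)=i(4\tau)^{-1/3}e^{i\theta_0-3i(\tau/2)^{1/3}}+O(\tau^{-1/2}),\quad \tau>0.
\label{a6}
\end{equation}
\end{proposition}

The function $\Phi$ and its asymptotics are known from a different context; see
Section~\ref{sec.rel}. A proof of the proposition is included below.

\subsection{Second main result: the evolution of a jump}

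\begin{theorem}\label{thm.2}
Let $u_0$ have a jump of size $\kappa$ at $\zeta$, and let $T>0$. Denote
$\ell=\log(1/\abs{\zeta-z})$. Then
\begin{equation}
u(t,z)=\kappa\, e^{-\frac{5}{6}i\pi^2\abs{\kappa}^2t}\,\ell\,\Phi(\abs{\kappa}^2t\ell^2)+O(1),
\label{a7}
\end{equation}
uniformly in $\abs{t}\leq T$ and in all $z\in\bbD$ sufficiently close to $\zeta$. In particular,
uniformly in these $z$ and in $0<t\leq T$,
\begin{equation}
u(t,z)=i\frac{\kappa}{\abs{\kappa}}\Bigl(\frac{\abs{\kappa}\ell}{4t}\Bigr)^{1/3}
e^{i\vartheta(\abs{\kappa}^2t,\ell)}+O(t^{-1/2}).
\label{a8}
\end{equation}
\end{theorem}

Tangential approach to $\zeta$ is allowed, so these formulas also hold a.e.\ on $\bbT$ near
$\zeta$. By \eqref{a7}, the original logarithm survives only at distances larger than about
$\exp(-1/(\abs{\kappa}\sqrt{\abs{t}}))$ from $\zeta$. At smaller distances it is replaced by the
spiral \eqref{a8}. In particular, $u(t)$ has a jump at $\zeta$ only when $t=0$.

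Although $\abs{u(t,z)}$ grows more slowly than $\abs{u_0(z)}$, the Fourier coefficients do not
decay faster. Each jump keeps its amplitude and acquires a frequency dependent phase.

\begin{theorem}\label{thm.3}
Let $u_0=P\varphi$ have jumps of sizes $\kappa_1,\dots,\kappa_m$ at $\zeta_1,\dots,\zeta_m$, and
let $\varphi$ be of class $C^2$, up to the endpoints, on each arc between these points. Then for
every $t>0$,
$$
\wh u(t,n)=\frac1n\sum_{j=1}^m\kappa_j\,\overline{\zeta_j}^{\,n}\,
e^{i\vartheta(\abs{\kappa_j}^2t,\log n)}+O\Bigl(\frac1{n(\log n)^{1/3}}\Bigr),\quad n\to\infty.
$$
\end{theorem}

At $t=0$ the same formula holds with the exponentials replaced by one.

\subsection{Related results and alternative methods}\label{sec.rel}
The persistence of regularity on the \emph{whole} circle was proved in \cite{GG1} for Sobolev
spaces and in \cite{GGT} for analytic functions. The papers \cite{GK} and \cite{GP2} construct the
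flow on $\BMOA$ and on $\calH^2$, and \cite{GK} also proves ill-posedness in $L^\infty$. We are
not aware of earlier results on local regularity or on the form of the singularities.

The inverse spectral theory of compact Hankel operators is developed in \cite{GG3}. Non-compact
operators are treated in \cite{GP1} (finite spectrum) and in \cite{GPT} (simple spectrum). The
latter paper shows that the spectral map need not be onto, and that solutions in $\BMOA$ need not
be almost periodic. We do not use a spectral map.

The function $\Phi$ is related to the solution of the degenerate third Painlev\'e equation found
by Suleimanov \cite{Sul} and studied by Kitaev \cite{Kit}. It is a section of the \emph{rogue wave
of infinite order} $\Psi^+(X,T)$ of Bilman, Ling and Miller \cite{BLM}: a comparison of the
Riemann--Hilbert problems gives $\Psi^+(0,T)=4\overline{\Phi(8T)}$. The large $T$ asymptotics of
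$\Psi^+$ was obtained in \cite{BLM} by the steepest descent method of \cite{DZ}; see also
\cite{BM}. Section~\ref{sec.e} adapts the argument of \cite{BLM} to the perturbations that occur
in our problem.

\subsection{Some ideas of the proof}
For Theorem~\ref{thm.1}, we rewrite \eqref{a3} as a Fredholm equation on the time interval
$[0,t]$, with a kernel that depends locally on $z$. A singularity at a new point would force
$\Sigma$ to have a unimodular eigenvalue, and we show that it has none.

For Theorem~\ref{thm.2}, the key observation is that for each fixed $z$ the function
$t\mapsto u(t,z)$ is a potential of a Zakharov--Shabat system \emph{in the time variable}. As in
the dressing method \cite{ZS}, it can therefore be recovered from a matrix factorisation problem
in the spectral parameter $\lambda$. The data of this problem involve the resolvent of $H_{u_0}^2$
only near $\lambda=\infty$, where it is given by a convergent series. This is why we need no
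information about the spectrum of $H_{u_0}$. Near a jump, the data are explicit up to a bounded
factor, and $\ell$ becomes a large parameter.

The exponent $1/3$ has a simple heuristic explanation, which is not used in the proofs. The
function $U=\ell\Phi(t\ell^2)$ solves $i\partial_t\partial_\ell U=2\abs{U}^2\partial_\ell U$, so
$\partial_\ell U=e^{i\theta}$ with $\partial_t\theta=-2\abs{U}^2$. Thus $\ell\mapsto U$ is a plane
curve parameterised by arc length. If it winds around the origin, then
$\abs{U}\approx1/\abs{\partial_\ell\theta}$, and the self-similar solution of
$\partial_t\theta\,(\partial_\ell\theta)^2=-2$ is $\theta=-3(t\ell^2/2)^{1/3}$.

\subsection{The structure of the paper}
Theorem~\ref{thm.1} is proved in Section~\ref{sec.b}. The factorisation problem is introduced in
Section~\ref{sec.c}, its data near a jump are computed in Section~\ref{sec.d}, and it is solved
asymptotically in Section~\ref{sec.e}. Theorems~\ref{thm.2} and \ref{thm.3} are proved in
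Section~\ref{sec.f}.

\section{Conservation of the singular support}\label{sec.b}

\subsection{Local regularity of Hankel operators}
Let $\Delta_j$, $j\geq0$, be a smooth Littlewood--Paley decomposition on $\bbT$. For $r>0$ and
$q\in\{2,\infty\}$, let $B^r_q$ be the Besov space defined by
$\norm{\Delta_jf}_{L^q}=O(2^{-jr})$. For non-integer $r$ we have $B^r_\infty=C^r$. We say that $f$
is in $B^r_q$ on an open arc $J$ if $\chi f\in B^r_q$ for all $\chi\in C_0^\infty(J)$.

If $g\in L^1$ vanishes near an arc, then $Pg$ is holomorphic near this arc. Hence, if $g\in L^1$
is in $B^r_q$ on $J$, then so is $Pg$; in the case of $C^r$, this regularity holds up to $J$ from
inside the disk. For $z\in\bbD$ and $v,f\in\calH^2$, put $R_z=(I-zS^*)^{-1}$ and note that
\begin{equation}
R_zv(\omega)=\frac{\omega v(\omega)-zv(z)}{\omega-z},\qquad (R_zv,f)=P(v\overline f)(z).
\label{b1}
\end{equation}

\begin{lemma}\label{lma.b1}
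Let $v\in L^2$ and $f\in\calH^p$, $2\leq p<\infty$.
\begin{enumerate}[\rm (i)]
\item
If $v\in B^r_q$ on $J$ and $r>1/p$, then $P(v\overline f)\in B^{r-1/p}_q$ on $J$.
\item
If $v\in C^r$ on $J$ ($r$ non-integer) and $f$ is H\"older continuous on $J$, then
$P(v\overline f)\in C^r$ on $J$.
\item
If $v\in\calH^2$ extends holomorphically to a neighbourhood of $J$, then $P(v\overline f)$ extends
to the same neighbourhood.
\end{enumerate}
In each case, the local norms of $P(v\overline f)$ are bounded in terms of the norms that appear
in the hypothesis.
\end{lemma}

\begin{proof}
In (i) and (ii) we may replace $v$ by $g=\chi v$, where $\chi\in C_0^\infty(J)$ equals one near a
given compact subarc. Since $\overline f$ has no positive frequencies,
$$
\Delta_jP(g\overline f)=\sum_{l\geq j-2}\Delta_jP(\Delta_lg\cdot\overline{f_l}),\qquad
f_l=\sum_{m\leq l+2}\Delta_mf.
$$
Bernstein's inequality $\norm{f_l}_{L^\infty}\leq C2^{l/p}\norm{f}_{L^p}$ gives (i). For bounded
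$f$, the same argument gives no loss of regularity. In (ii), write
$f=P(\chi_1f)+P((1-\chi_1)f)$, where $\chi_1\in C_0^\infty(J)$ equals one near the support of
$\chi$. The first term is bounded and the second is smooth near the support of $g$, so (ii)
follows. In (iii), the $\calH^2$-valued function $z\mapsto R_zv$ extends holomorphically by
\eqref{b1}.
\end{proof}

\subsection{Absence of unimodular eigenvalues}

\begin{lemma}\label{lma.b2}
Let $u_0\in\calH^2$ and $\abs{z}=1$. If $f=z\Sigma f$, then $f=0$.
\end{lemma}

\begin{proof}
We have $\norm{S^*f}=\norm{f}$, so $f=Sh$, and
$$
f_1:=e^{itH^2}f=ze^{itK^2}h.
$$
For $\lambda>0$, denote $G_H=(\lambda+H^2)^{-1}$ and $G_K=(\lambda+K^2)^{-1}$. In the variational
formula
$$
(G_Hf,f)=\sup_{g\in\Dom H}\bigl(2\Re(f,g)-\lambda\norm{g}^2-\norm{Hg}^2\bigr),
$$
let us restrict $g$ to $S\Dom K$. Since $HS=K$, we obtain $(G_Hf,f)\geq(G_Kh,h)$. The unitary
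groups commute with the corresponding resolvents, so $(G_Hf_1,f_1)\geq(G_Kf_1,f_1)$. On the other
hand, \eqref{a2} gives
$$
G_K=G_H+c\,(\cdot,G_Hu_0)G_Hu_0,\quad c>0.
$$
Hence $f_1\perp G_Hu_0$ for all $\lambda>0$, i.e.\ $f_1$ is orthogonal to the cyclic subspace of
$H^2$ generated by $u_0$. The orthogonal complement of this subspace reduces both $H^2$ and $K^2$,
and on it they coincide. Therefore $Sh=e^{-itH^2}f_1=e^{-itK^2}f_1=zh$, and so $h=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.1}}
We may assume that $t>0$, since $\overline{u(-t,\overline z)}$ is also a solution. The $C^\infty$
case follows from the $C^r$ case. Below, \emph{regular} means either $C^r$ on $J$, or holomorphic
in a fixed neighbourhood of $J$, with locally uniform bounds.

1) For $0\leq s\leq t$, put $g_s=e^{-isH^2}u_0$ and $\wt g_s=e^{-isK^2}u_0$. We have
$$
g_s=u_0+H(Hp_s),\qquad p_s=\psi_s(H^2)u_0,\qquad \psi_s(\lambda)=(e^{-is\lambda}-1)/\lambda,
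$$
where $p_s$ and $Hp_s$ are bounded in $\calH^2$. In the $C^r$ case, Lemma~\ref{lma.b1}(i) with
$p=2$ shows that $Hp_s$ is H\"older continuous on $J$, and then part (ii) shows that $g_s$ is
regular. In the analytic case we use part (iii). The same argument applies to $\wt g_s$, because
the symbol $S^*u_0$ of $K$ is regular. It follows that
$$
M_z(s,s'):=P\bigl(g_{s'}\overline{S\wt g_s}\bigr)(z)
$$
is a regular function of $z$, uniformly in $s,s'\in[0,t]$. Let $M_z$ be the Hilbert--Schmidt
operator in $L^2(0,t)$ with this kernel.

2) By \eqref{a2} and Duhamel's formula, $\Sigma=S^*-iAB$, where
$$
A\phi=\int_0^t\phi(s)g_s\,ds,\qquad (Bf)(s)=(f,S\wt g_s).
$$
By \eqref{b1}, $BR_zA=M_z$. If $z\in\bbD$ and $I+izM_z$ is invertible, then
$$
(I-z\Sigma)^{-1}=R_z-izR_zA(I+izM_z)^{-1}BR_z,
$$
and \eqref{a3} becomes
\begin{equation}
u(t,z)=g_t(z)-iz\int_0^tg_s(z)\bigl[(I+izM_z)^{-1}M_z(\cdot,t)\bigr](s)\,ds.
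\label{b2}
\end{equation}
If $I+izM_z$ is invertible for all $z\in J$, then it is also invertible for nearby $z$, and
\eqref{b2} shows that $u(t)$ belongs to the required class on $J$.

3) Let $z\in J$ and $\phi=-izM_z\phi$. The function $A\phi\in\calH^2$ is H\"older continuous near
$z$ with an exponent greater than $1/2$. By \eqref{b1} and dominated convergence,
$R_{\varrho z}A\phi$ converges in $\calH^2$ to some $f$ as $\varrho\uparrow1$. We have
$Bf=M_z\phi$, and so
$$
(I-zS^*)f=A\phi=-izABf.
$$
This means that $f=z\Sigma f$. By Lemma~\ref{lma.b2}, $f=0$, and so $\phi=-izBf=0$. Since $M_z$ is
compact, $I+izM_z$ is invertible. \qed

\section{A factorisation problem}\label{sec.c}

We denote $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\sigma_3=\diag(1,-1)$.

\subsection{The Zakharov--Shabat system}
Let $u\in\BMOA$ and $H=H_u$. For large $\lambda\in\bbC$, put
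$$
a=\sum_{n\geq0}\lambda^{-n}H^{2n}\1,\qquad b=\sum_{n\geq0}\lambda^{-n}H^{2n+1}\1.
$$
Let $a^*$, $b^*$ be the same series with the functions $H^m\1$ replaced by their complex
conjugates on $\bbT$. For real $\lambda$ we have $a^*=\overline a$, $b^*=\overline b$ and
\begin{equation}
P(u\overline a)=b,\qquad P(u\overline b)=\lambda(a-\1).
\label{c1}
\end{equation}
It follows that, for all large $\lambda$,
$$
c:=a^*-\lambda^{-1}\overline ub\in\1+z\calH^1,\qquad d:=b^*-\overline ua\in z\calH^1.
$$
Thus the matrix
$$
Y(z,\lambda)=\mat{a}{d}{\lambda^{-1}b}{c}
$$
is holomorphic in $z\in\bbD$. As $\lambda\to\infty$,
\begin{equation}
Y=I+O(\lambda^{-1}),\qquad Y_{21}=u(z)\lambda^{-1}+O(\lambda^{-2}).
\label{c2}
\end{equation}
For real $\lambda$, the function $\det Y=\abs{a}^2-\lambda^{-1}\abs{b}^2$ is real valued on $\bbT$
and belongs to $\calH^1$. So it is constant in $z$ and equals $(a,\1)$. In particular,
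$\abs{\det Y-1}\leq1/2$ for $\abs{\lambda}\geq3\norm{H}^2$.

\begin{proposition}\label{prp.c1}
Let $u_0\in\BMOA$, and let $Y(t,z,\lambda)$ be the matrix corresponding to $u(t)$. For all
$t\in\bbR$ and $z\in\bbD$,
\begin{equation}
Y(t,z,\lambda)=e^{it\lambda\sigma_3/2}\,Y(0,z,\lambda)\,\calE(t,z,\lambda),
\label{c3}
\end{equation}
where $\calE$ is an entire function of $\lambda$.
\end{proposition}

\begin{proof}
1) First let $u_0$ be smooth and let $\lambda$ be real. By Proposition~\ref{prp.a}(i), the
operator $\calD=\partial_t+iT_{\abs{u}^2}$ commutes with $H^2$. Also, $\calD u=0$ and
$\calD\1=iH^2\1$. Since $a=(I-H^2/\lambda)^{-1}\1$ and $b=(I-H^2/\lambda)^{-1}u$, we obtain
$\calD a=iHb$ and $\calD b=0$. Next,
$$
T_{\abs{u}^2}a=P\bigl(u(\overline b-d)\bigr)=Hb-ud,\qquad
T_{\abs{u}^2}b=\lambda P\bigl(u(\overline a-c)\bigr)=\lambda(b-uc).
$$
Hence
$$
\partial_ta=iud,\qquad \partial_tb=i\lambda(uc-b).
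$$
Put $w=\overline{(I-P)(\abs{u}^2u)}\in z\calH^2$, so that
$\partial_t\overline u=i(\abs{u}^2\overline u-w)$. Differentiating the definitions of $d$ and $c$,
we find
\begin{align*}
\partial_td&=(i\lambda d+i\abs{u}^2\overline b)-i(\abs{u}^2\overline u-w)a-i\abs{u}^2d
=i\lambda d+iwa,\\
\partial_tc&=-i\overline u\,\overline d-i\lambda^{-1}(\abs{u}^2\overline u-w)b
-i\overline u(uc-b)=i\lambda^{-1}wb.
\end{align*}
The four equations can be written as
$$
\partial_tY=\frac{i\lambda}2[\sigma_3,Y]+iY\mat{0}{w}{u}{0}.
$$
This identity extends to $z\in\bbD$ and to large complex $\lambda$. So \eqref{c3} holds, where
$\calE$ is the solution of
$$
\partial_t\calE=i\calE\mat{-\lambda/2}{w(t,z)}{u(t,z)}{\lambda/2},\qquad \calE|_{t=0}=I.
$$
This solution is entire in $\lambda$.

2) In general, approximate $u_0$ by $u_0^{\varrho}(z)=u_0(\varrho z)$, $\varrho\uparrow1$. By
Proposition~\ref{prp.a}, $u^\varrho(t)\to u(t)$ in $\calH^2$ and
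$\norm{H_{u^\varrho(t)}}=\norm{H_{u_0^\varrho}}\leq\norm{H_{u_0}}$. Hence $H_{u(t)}$ is bounded and
$H_{u^\varrho(t)}\to H_{u(t)}$ strongly. So, for fixed $t$ and $z$, the matrices $Y^\varrho$
converge to $Y$ uniformly on every large circle in the $\lambda$-plane. The entire functions
$\calE^\varrho$ then converge uniformly on these circles, and their limit is entire.
\end{proof}

\subsection{Solvability}
Let $G(y)$ be a $2\times2$ matrix function, holomorphic for $r\leq\abs{y}<\infty$. Assume that
$\det G$ has no zeros there and that $\det G\to1$ as $y\to\infty$. The \emph{factorisation
problem} for $G$ is to find a matrix function
$$
X(y)=I+X_1y^{-1}+\cdots,
$$
holomorphic at infinity, such that $Z=XG$ extends to an entire function. By Liouville's theorem,
$\det Z=1$ and the solution is unique. When it exists, we put
$$
\calU[G]=-(X_1)_{21}.
$$
The following lemma is standard.

\begin{lemma}\label{lma.c2}
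The problem is solvable if and only if there is no row $v\not\equiv0$, holomorphic and vanishing
at infinity, such that $vG$ is entire. Moreover, in the space of continuous matrix functions on
the circle $\abs{y}=r$ there is an open set $\calO$ with the following properties. The problem is
solvable if and only if $G\in\calO$, and $X$ (in particular $\calU[G]$) is the restriction of a
holomorphic function on $\calO$.
\end{lemma}

\begin{proof}
In the space of row-valued $L^2$ functions on the circle, let $P_-$ be the projection onto
negative frequencies. Let $\calO$ be the set of continuous $G$ for which the Toeplitz operator
$v\mapsto P_-(vG)$ is invertible on the range of $P_-$. For our $G$, the winding number of
$\det G$ is zero, so this operator is Fredholm of index zero \cite{CG}. Its kernel consists of the
rows $v$ described in the lemma. If the kernel is trivial, we find $X$ by solving
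$P_-((X-I)G)=-P_-G$, and the solution is holomorphic in $G\in\calO$. Conversely, if $X$ exists and
$v$ is in the kernel, then $vX^{-1}=vGZ^{-1}$ is entire and vanishes at infinity, so $v=0$.
\end{proof}

\subsection{The function $\Phi$}

\begin{lemma}\label{lma.c3}
Equation \eqref{a5} has a unique real analytic solution $\Phi$ on $\bbR$, and
$\Phi(-\tau)=\overline{\Phi(\tau)}$. For all real $t$ and $L$, the factorisation problem for
$G=e^{ity^2\sigma_3/2}e^{L\sigma_1/y}$ is solvable, and $\calU[G]=L\Phi(tL^2)$.
\end{lemma}

\begin{proof}
1) Denote $G^\sharp(y)=G(-\overline y)^*$, where the star is the matrix adjoint. Then
$GG^\sharp=I$. If $v$ is as in Lemma~\ref{lma.c2}, then $(vG)(vG)^\sharp=vv^\sharp$ is entire and
vanishes at infinity. On the imaginary axis it equals $\abs{vG}^2$, so $v=0$. (This is Zhou's
vanishing argument \cite{Zhou}.) Thus $X$ exists and is real analytic in $(t,L)$.

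In the same way $XX^\sharp=I$, and by uniqueness $X(-y)=\sigma_3X(y)\sigma_3$. So $X_1$ is
Hermitian and off-diagonal, with $(X_1)_{21}=-U$, where $U(t,L)=\calU[G]$. By scaling,
$U=L\Phi(tL^2)$ with $\Phi(\tau):=U(\tau,1)$. For $t=0$ we have $X=e^{-L\sigma_1/y}$, so
$\Phi(0)=1$.

2) Put $\Psi=Xe^{ity^2\sigma_3/2}=Ze^{-L\sigma_1/y}$. Comparing these two expressions, we obtain
$$
\partial_L\Psi\,\Psi^{-1}=y^{-1}\partial_LX_1,\qquad
\partial_t\Psi\,\Psi^{-1}=\tfrac i2\bigl(y^2\sigma_3+yM_1+M_2\bigr),
$$
where $X\sigma_3X^{-1}=\sigma_3+M_1y^{-1}+M_2y^{-2}+\cdots$. Here $M_1=2X_1\sigma_3$, and $M_2$ is
diagonal by parity. Since $(X\sigma_3X^{-1})^2=I$, we get $M_2=2\abs{U}^2\sigma_3$. The
coefficient of $y^{-1}$ in the compatibility condition is
$\partial_t\partial_LX_1=i\abs{U}^2[\sigma_3,\partial_LX_1]$. Its $(2,1)$ entry reads
$i\partial_t\partial_LU=2\abs{U}^2\partial_LU$, which is \eqref{a5}.

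3) Equation \eqref{a5} determines the Taylor coefficients of $\Phi$ at zero recursively. This
gives uniqueness, and hence the symmetry.
\end{proof}

\section{The data near a jump}\label{sec.d}

The flow commutes with rotations of $\bbT$, and if $u(t)$ is a solution, then so is
$\kappa u(\abs{\kappa}^2t)$. We may therefore assume that $\zeta=1$ and $\kappa=1$. Subtracting
from $\varphi$ a multiple of $\overline z$, we may also assume that
$\varphi(e^{\pm i0})=\pm i\pi$. Put
$$
L(z)=\log\frac1{1-z},\qquad
\beta(y)=\frac1\pi\arctan\frac\pi y=\frac1y-\frac{\pi^2}{3y^3}+O(y^{-5}).
$$
For $y_0>\pi$, let $\calB$ be the Banach space of bounded holomorphic matrix functions in
$\abs{y}>y_0$ that vanish at infinity. For $E\in I+\calB$ and $L\in\bbC$, denote
\begin{equation}
G_{t,E,L}(y)=e^{ity^2\sigma_3/2}\,E(y)\,e^{\beta(y)L\sigma_1}.
\label{d1}
\end{equation}

\begin{proposition}\label{prp.d}
There exist $y_0$, a disk $\calN$ centred at $1$ and a holomorphic map $E:\bbD\to I+\calB$, bounded
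on $\calN\cap\bbD$, such that
\begin{equation}
u(t,z)=e^{-i\pi^2t}\,\calU[G_{t,E(z),L(z)}]
\label{d2}
\end{equation}
whenever the factorisation problem on the right is solvable. If $\varphi$ is of class $C^2$ on each
side of $1$, up to $1$, then also
\begin{equation}
\int_{\calN\cap\{\abs{z}=1-1/n\}}\bigl(\norm{E'(z)}_\calB^2+\norm{E''(z)}_\calB\bigr)\abs{dz}
=O(n^{3/4}).
\label{d3}
\end{equation}
\end{proposition}

\begin{proof}
1) Let $\lambda=\mu^{-2}$, and let $a$, $b$ correspond to $u_0$. The operator
$Hf=P(\varphi\overline f)$ is bounded on every $\calH^p$, $1<p<\infty$. So, for any given $p$, the
series for $a$ and $b$ converge in $\calH^p$ when $\abs{\mu}$ is small. Put
$$
Y_+=\mat{a}{\mu b^*}{\mu b}{a^*}\mat{1}{-\mu\overline\varphi}{0}{1},\qquad
Y_-=\mat{a}{\mu b^*}{\mu b}{a^*}\mat{1}{0}{-\mu\varphi}{1}.
$$
Relations \eqref{c1} remain true with $\varphi$ in place of $u$. Hence the entries of $Y_+$ are in
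$\calH^p$, and those of $Y_-$ are in $\overline{\calH^p}$. On $\bbT$ we have
$$
Y_+=Y_-\Omega_\varphi,\qquad
\Omega_\varphi=\mat{1}{-\mu\overline\varphi}{\mu\varphi}{1-\mu^2\abs{\varphi}^2}.
$$

2) Define $\beta$, small with $\mu$, by $\sin\pi\beta=\pi\mu$. Let $D_+=\diag(\cos\pi\beta,1)$ and
$D_-=\diag(1,\cos\pi\beta)$. A direct calculation gives
$$
D_-^{-1}\Omega_{\pm i\pi}D_+=e^{\pm i\pi\beta\sigma_1}.
$$
On the other hand, $L-\overline L=i(\pi-\theta)$ at the point $e^{i\theta}$, $0<\theta<2\pi$, and
this function has the same one-sided limits $\pm i\pi$ as $\varphi$. Therefore
$$
V_0=D_-^{-1}\Omega_\varphi D_+-e^{\beta(L-\overline L)\sigma_1}
$$
is of class $C^\alpha$ near $1$ for some $0<\alpha<1$, and $V_0(1)=0$. Put
$$
E_+=Y_+D_+e^{-\beta L\sigma_1},\qquad E_-=Y_-D_-e^{-\beta\overline L\sigma_1}.
$$
For any given $p$ and all small $\abs{\mu}$, these matrices have entries in $\calH^p$ and
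$\overline{\calH^p}$ respectively, and
\begin{equation}
E_+=E_-V=P(E_-V),\qquad V=I+e^{\beta\overline L\sigma_1}V_0\,e^{-\beta L\sigma_1}\in L^2.
\label{d4}
\end{equation}
For $\theta\not=0$, the $j$'th derivatives in $\theta$ of the two exponential factors are
$O(\abs{\theta}^{-\abs{\beta}-j})$. So $V\in C^{\alpha/2}$ near $1$ if $\abs{\beta}\leq\alpha/4$.
Take $p>2/\alpha$. By \eqref{d4} and Lemma~\ref{lma.b1}(i), $E_+$ is H\"older continuous near $1$.
In particular, it is bounded in $\calN\cap\bbD$ for some disk $\calN$, uniformly for small
$\abs{\mu}$.

3) Put $y=\mu^{-1}\cos\pi\beta$. This is a conformal change of variable near $\mu=0$, with
$\lambda=y^2+\pi^2$ and $\beta=\beta(y)$. Define $E=(\cos\pi\beta)^{-1}D_-E_+$; this matrix equals
$I$ at $\mu=0$. Denote $\Lambda_y=\diag(1,y)$. Then $\Lambda_y\Lambda_\mu=D_-$ and
$D_+D_-=(\cos\pi\beta)I$. Comparing the definitions of $Y$ and $Y_+$, we obtain
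$$
\Lambda_y\,Y(0,z,\lambda)\mat{1}{h(z)}{0}{1}\Lambda_y^{-1}=D_-Y_+D_-^{-1}=E\,e^{\beta L\sigma_1}.
$$
Here $h=\overline{u_0}-\overline\varphi\in z\calH^2$ does not depend on $\lambda$. Let us
substitute this into \eqref{c3} and take the first column. We find
$$
e^{-i\pi^2t\sigma_3/2}\binom{Y_{11}(t,z,\lambda)}{y\,Y_{21}(t,z,\lambda)}
=G_{t,E(z),L(z)}(y)\,\mathbf e(y),
$$
where the column $\mathbf e$ is entire in $y$. Multiply both sides by the solution $X$ on the left.
The right side becomes entire, and the left side is bounded at infinity by \eqref{c2}. So both are
constant. The coefficient of $y^{-1}$ in the second component gives
$$
e^{-i\pi^2t/2}(X_1)_{21}+e^{i\pi^2t/2}u(t,z)=0,
$$
which is \eqref{d2}.

4) In the $C^2$ case, let $\abs{\beta}\leq1/12$. Near $\theta=0$ the function $V$ is continuous,
and for $\theta\not=0$ we have $V'=O(\abs{\theta}^{-1/6})$ and $V''=O(\abs{\theta}^{-7/6})$. So the
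$L^2$ modulus of continuity of $V'$ near $1$ is $O(\eps^{1/3})$, i.e.\ $V\in B_2^{4/3}$ near $1$.
Lemma~\ref{lma.b1}(i) with $p=12$ gives $E_+\in B_2^{5/4}$ near $1$. Hence, after shrinking
$\calN$, on the arc in \eqref{d3} we have
$$
\norm{\partial_zE_+}_{L^2}=O(1),\qquad \norm{\partial_z^2E_+}_{L^2}=O(n^{3/4}),
$$
uniformly for small $\abs{\mu}$. Cauchy's formula in $\mu$ gives \eqref{d3} after an increase of
$y_0$.
\end{proof}

\section{Asymptotic solution of the factorisation problem}\label{sec.e}

\subsection{Statement}
In this section the independent variable is denoted by $k$.

\begin{proposition}\label{prp.e}
For every $m>0$ there exists $N_0$ such that the following holds. Let $N\geq N_0$, and let
$\gamma_1,\gamma_3\in\bbC$ satisfy $\abs{\gamma_1},\abs{\gamma_3}\leq m$. Let $F$ be a holomorphic
matrix function in $\abs{k}>1/2$, with $F(\infty)=I$ and $\norm{F-I}\leq mN^{-1/2}$. Then the
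factorisation problem for
$$
G(k)=e^{-iNk^2\sigma_3/2}F(k)\,e^{i\Theta(k)\sigma_1},\qquad
\Theta(k)=\sqrt2\Bigl(\frac{N+\gamma_1}k+\frac{\gamma_3}{k^3}\Bigr),
$$
is solvable, and
\begin{equation}
w_N(F,\gamma_1,\gamma_3):=e^{2i\gamma_1-i\gamma_3/2}(X_1)_{21}
=\frac{e^{i\theta_0-3iN}}{\sqrt2}+O(N^{-1/2}),
\label{e1}
\end{equation}
with a constant that depends only on $m$.
\end{proposition}

We will construct a parametrix $\Pi$ which approximates $Xe^{-iNk^2\sigma_3/2}$ in the case $F=I$.

\subsection{The phase function}
Let $R(k)=k\sqrt{1+2/k^2}$, with the cut $[-i\sqrt2,i\sqrt2]$, and put
$$
h=\frac{R^3}{2k},\qquad f=\gamma_1\frac Rk+\gamma_3R\Bigl(\frac1{k^3}-\frac1{4k}\Bigr).
$$
Both functions are even and change sign across the cut. At infinity,
\begin{equation}
Nh+f=\tfrac12Nk^2+\tfrac32N+\gamma_1-\tfrac14\gamma_3+O(k^{-2}).
\label{e2}
\end{equation}
The function $Nh+f-\Theta$, continued from the right half-plane, is holomorphic at $k=0$. Further,
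$h'=R(k^2-1)/k^2$, so that $h'(1)=0$ and $h''(1)>0$.

For $\Re k>0$ and $\phi=\arg k$, we have $h=\frac12\eta^{3/2}$ with $\eta=k^{-2/3}(k^2+2)$, and
$$
\Im\eta=2\abs{k}^{-2/3}\sin\tfrac{2\phi}3\,\bigl(\abs{k}^2\cos\tfrac{2\phi}3-1\bigr).
$$
Since $\abs{\arg\eta}<2\pi/3$, the functions $\Im h$ and $\Im\eta$ have the same sign. Let $\Gamma$
be the closed curve formed by the arc $\abs{k}^2\cos\frac{2\phi}3=1$, $\abs{\phi}\leq\pi/2$, and
its reflection in the imaginary axis. It passes through $\pm1$ and $\pm i\sqrt2$, and $h$ is real
on it. In the right half-plane,
\begin{equation}
\Im h\ \text{ has the sign of }\ \Im k\ \text{ outside $\Gamma$, and of }\ -\Im k\
\text{ inside $\Gamma$.}
\label{e3}
\end{equation}

\subsection{The outer parametrix}
Put $\nu=\frac{\log2}{2\pi}$ and $\sigma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
With principal branches, define
$$
\psi=\frac1{4i}\log\frac{k+i\sqrt2}{k-i\sqrt2},\qquad
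q=\Bigl(\frac{\sqrt3k-R}{\sqrt3k+R}\Bigr)^{-i\nu},\qquad
M=e^{\psi\sigma}q^{\sigma_3}e^{-if\sigma_3}.
$$
The fraction in the definition of $q$ belongs to $(-\infty,0]$ exactly when $k\in[-1,1]$, and it is
increasing on $(0,1]$. Thus $M$ is holomorphic outside the cut and the segment $[-1,1]$. Let the
subscripts $r$ and $l$ denote the boundary values on the cut from the right and from the left.
Then $\psi_r=\psi_l+\pi/2$ and $q_rq_l=1$. It follows that
\begin{equation}
M_r=M_l\sigma\ \text{ on the cut},\qquad M(k+i0)=M(k-i0)2^{\sigma_3}\ \text{ on }(0,1).
\label{e4}
\end{equation}
Moreover, $M(-k)=\sigma_3M(k)\sigma_3$, $\det M=1$, and $M=O(\abs{k^2+2}^{-1/4})$ for
$1/2\leq\abs{k}\leq2$.

Surround the part of $\Gamma$ in the first quadrant by a lens. This is a region in the same
quadrant, bounded by two smooth arcs that join $1$ to $i\sqrt2$, one on each side of $\Gamma$. The
shape of these arcs near their endpoints is specified in Section~\ref{sec.loc}. Reflect the lens
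in both axes. Put
\begin{gather*}
C_0=I,\qquad C_1=\mat{1}{0}{1}{1},\qquad C_{-1}=\mat{1}{-1}{0}{1},\\
C_2=\mat{1}{-1/2}{1}{1/2},\qquad C_{-2}=\mat{1/2}{-1}{1/2}{1}.
\end{gather*}
Observe that $C_{\pm2}=Q\,2^{\pm\sigma_3/2}$, where
$Q=\frac1{\sqrt2}\left(\begin{smallmatrix}1&-1\\1&1\end{smallmatrix}\right)$ satisfies
$Q\sigma_3Q^{-1}=\sigma_1$.

We define a piecewise constant matrix $C(k)$ as follows. In the right half-plane, $C=C_{\pm1}$ in
the upper and the lower lens, $C=C_{\pm2}$ in the rest of the interior of $\Gamma$ for
$\pm\Im k>0$, and $C=C_0$ elsewhere. In the left half-plane, $C(k)=\sigma_3C(-k)\sigma_3$. The
outer parametrix is
$$
\Pi_0=Me^{-iNh\sigma_3}C^{-1};\qquad \Pi_0(-k)=\sigma_3\Pi_0(k)\sigma_3.
$$

\begin{lemma}\label{lma.e2}
The matrix $\Pi_0$ is holomorphic outside the origin and the boundaries of the lenses, and
$\Pi_0e^{i\Theta\sigma_1}$ is holomorphic at the origin. On the boundaries of the lenses, away from
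fixed neighbourhoods of $\pm1$ and $\pm i\sqrt2$, the two boundary values satisfy
$\Pi_{0-}\Pi_{0+}^{-1}=I+O(e^{-cN})$ with $c>0$.
\end{lemma}

\begin{proof}
We have $C_2=C_{-2}2^{\sigma_3}$ and $C_{\pm2}=\sigma_3C_{\mp2}\sigma_3\sigma$. By \eqref{e4} and
the symmetry, there are no jumps on the real segment or on the cut. Near the origin, for $\Re k>0$
and $\pm\Im k>0$,
$$
\Pi_0e^{i\Theta\sigma_1}=e^{\psi\sigma}(2^{\mp1/2}q)^{\sigma_3}e^{i(\Theta-Nh-f)\sigma_3}Q^{-1},
$$
and each factor continues holomorphically to a neighbourhood of the origin.

Across a boundary of a lens, $C$ changes to $CS_0$ with a unipotent triangular $S_0$, and the jump
is $Me^{-iNh\sigma_3}S_0^{\pm1}e^{iNh\sigma_3}M^{-1}$. The matrix $S_0$ is lower triangular for the
pairs $(C_0,C_1)$ and $(C_{-1},C_{-2})$, and on the corresponding arcs $\Im h>0$ by \eqref{e3}. It
is upper triangular for the pairs $(C_0,C_{-1})$ and $(C_1,C_2)$, where $\Im h<0$. This proves the
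last claim.
\end{proof}

\subsection{The local parametrices}\label{sec.loc}
Fix small disjoint disks, independent of $N$, centred at $\pm1$ and $\pm i\sqrt2$.

\begin{lemma}\label{lma.e3}
In each of these disks there is a holomorphic matrix $\Pi$ with $\det\Pi=1$, such that
$\Pi\,\Pi_0^{-1}=I+O(N^{-1/2})$ on the boundary of the disk and
\begin{equation}
\norm{\Pi(k)}^2=O\bigl(\min\{N^{1/3},\abs{k^2+2}^{-1/2}\}\bigr),\quad k\in\Gamma.
\label{e5}
\end{equation}
\end{lemma}

\begin{proof}
By the symmetry $k\mapsto-k$, it suffices to consider the points $1$ and $i\sqrt2$.

1) Near $1$, let $\xi=(N(h-h(1)))^{1/2}$ be the conformal coordinate that increases along the real
axis. The curve $\Gamma$ corresponds to imaginary $\xi$. We choose the boundaries of the lenses to
be the rays $\arg\xi=\pm\pi/4,\pm3\pi/4$. Consider the Weber system
$$
W'=\mat{-2i\xi}{p_1}{p_2}{2i\xi}W,\qquad p_1p_2=-4\nu.
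$$
For $\abs{j}\leq2$, it has a unique entire solution $W_j$ such that, for every $\eps>0$,
\begin{equation}
W_j=(I+O(\xi^{-1}))\,\xi^{-i\nu\sigma_3}e^{-i\xi^2\sigma_3},\qquad
\abs{\arg\xi-j\pi/2}\leq\pi/2-\eps;
\label{e6}
\end{equation}
see e.g.\ \cite[Chapter 1]{FIKN}. These solutions are related by Stokes matrices,
\begin{gather*}
W_1=W_0\mat{1}{0}{s_1}{1},\qquad W_2=W_1\mat{1}{s_2}{0}{1},\\
W_{-1}=W_0\mat{1}{s_3}{0}{1},\qquad W_{-2}=W_{-1}\mat{1}{0}{s_4}{1}.
\end{gather*}
Also $W_2=W_{-2}2^{\sigma_3}$, because $e^{2\pi\nu}=2$. This relation forces $s_1s_2=-1/2$,
$s_3=2s_2$ and $s_4=s_1/2$. Conjugating the system by a constant diagonal matrix, we may assume
that $s_1=1$. Then $W_j=W_0C_j$ for all $j$. Put
$$
\Pi=\bigl(Me^{-iNh(1)\sigma_3}\xi^{i\nu\sigma_3}\bigr)W_0(\xi).
$$
The fraction in the definition of $q$ has a simple zero at $1$. So the factor in brackets is
holomorphic in the disk; it has determinant one and is bounded uniformly in $N$. On the boundary
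of the disk, $\abs{\xi}$ is of order $N^{1/2}$, and \eqref{e6} gives the required matching. It also
shows that $\Pi$ is bounded on $\Gamma$.

2) Near $i\sqrt2$, let $\xi$ be the conformal coordinate with $\frac23\xi^{3/2}=iNh$,
$0<\arg\xi<2\pi$. Here $\arg\xi=0$ and $\arg\xi=2\pi$ are the right and the left side of the cut,
and $\Gamma$ corresponds to $\arg\xi=\pi/3,\,5\pi/3$. We choose the boundaries of the lenses to be
the rays $\arg\xi=\pi/6,\,2\pi/3,\,4\pi/3,\,11\pi/6$. Put
$$
v_1=2\sqrt\pi e^{-i\pi/3}\Ai(e^{-4\pi i/3}\xi),\qquad
v_2=2\sqrt\pi e^{i\pi/3}\Ai(e^{-2\pi i/3}\xi),\qquad
\calA=\mat{v_1}{v_2}{v_1'}{v_2'}.
$$
Then $v:=v_1+v_2=2\sqrt\pi\Ai(\xi)$. Denote $e_-=\xi^{-1/4}e^{-\frac23\xi^{3/2}}$ and
$e_+=i\xi^{-1/4}e^{\frac23\xi^{3/2}}$. The classical asymptotics of the Airy function give
\begin{align*}
v_1&\sim e_-\quad(\pi/3<\arg\xi\leq2\pi),& v&\sim e_-\quad(0\leq\arg\xi<\pi),\\
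v_2&\sim e_+\quad(0\leq\arg\xi<5\pi/3),& v&\sim e_+\quad(\pi<\arg\xi\leq2\pi).
\end{align*}
These hold with relative error $O(\xi^{-3/2})$ in closed subsectors, and they may be
differentiated. In the five sectors, in the order of increasing $\arg\xi$, the first row of
$\calA C$ is
$$
(v,\,v_2-v/2),\quad (v,\,v_2),\quad (v_1,\,v_2),\quad (v_1,\,v),\quad (v_1-v/2,\,v).
$$
In the first and the last sector, $v$ is exponentially small. So in all five sectors
\begin{equation}
\calA C=M_0\bigl(I+O(\xi^{-3/2})\bigr)e^{-iNh\sigma_3},\qquad
M_0=\xi^{-\sigma_3/4}\mat{1}{i}{-1}{i}.
\label{e7}
\end{equation}
On the cut, $M_{0r}=M_{0l}\sigma$. By \eqref{e4}, the matrix $MM_0^{-1}$ has no jump there. It is
$O(\abs{k-i\sqrt2}^{-1/2})$, and so it is holomorphic in the disk. By the maximum principle, it is
$O(N^{1/6})$. Put $\Pi=MM_0^{-1}\calA(\xi)$; then $\det\Pi=1$. By \eqref{e7},
$\Pi\,\Pi_0^{-1}=I+O(N^{-1})$ on the boundary of the disk. On $\Gamma$ we have $\Pi=O(\norm{M})$ for
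$\abs{\xi}\geq1$, and $\Pi=O(N^{1/6})$ for $\abs{\xi}\leq1$. Since $\abs{\xi}$ is of order
$N^{2/3}\abs{k-i\sqrt2}$, this gives \eqref{e5}.
\end{proof}

\subsection{Proof of Proposition~\ref{prp.e}}
1) Outside the four disks put $\Pi=\Pi_0$. Then \eqref{e5} holds on the whole of $\Gamma$. Let
$\Gamma_*$ be the union of $\Gamma$, the four circles, and the parts of the boundaries of the
lenses outside the disks. This contour does not depend on $N$. We orient its arcs so that the $+$
side of $\Gamma$ is the interior, and define
$$
I+V=\Pi F\Pi^{-1}\ \text{ on }\Gamma,\qquad
I+V=\Pi_-\Pi_+^{-1}\ \text{ on }\Gamma_*\setminus\Gamma.
$$
By Lemmas~\ref{lma.e2} and \ref{lma.e3}, and since $\abs{k^2+2}^{-1/2}$ is integrable on $\Gamma$,
$$
\norm{V}_{L^\infty}=O(N^{-1/6}),\qquad \norm{V}_{L^1}=O(N^{-1/2}).
$$
The Cauchy projections are bounded in $L^2(\Gamma_*)$. So for large $N$ a Neumann series gives a
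solution of the Riemann--Hilbert problem $\calR_+=\calR_-(I+V)$, $\calR(\infty)=I$, in the form
$$
\calR(k)=I+\frac1{2\pi i}\int_{\Gamma_*}\frac{\calR_-(s)V(s)}{s-k}\,ds,\qquad
\norm{\calR_--I}_{L^2}=O(\norm{V}_{L^2}).
$$
In particular, $\calR=I+\calR_1k^{-1}+\cdots$ at infinity, where
$\calR_1=O(\norm{V}_{L^1}+\norm{V}_{L^2}^2)=O(N^{-1/2})$.

2) The product $\calR\Pi$ has no jump on $\Gamma_*\setminus\Gamma$, and
$(\calR\Pi)_+=(\calR\Pi)_-F$ on $\Gamma$. Put
$$
\delta=q(\infty)e^{-i(3N/2+\gamma_1-\gamma_3/4)}
$$
and define
$$
X=\delta^{-\sigma_3}\calR\Pi e^{iNk^2\sigma_3/2}\ \text{ outside }\Gamma,\qquad
Z=\delta^{-\sigma_3}\calR\Pi e^{i\Theta\sigma_1}\ \text{ inside }\Gamma.
$$
By Lemma~\ref{lma.e2}, $Z$ is holomorphic inside $\Gamma$. The $L^2$ boundary values on $\Gamma$
satisfy $Z=XG$, so $XG$ extends to an entire function. By \eqref{e2},
$$
X=\delta^{-\sigma_3}\calR\,e^{\psi\sigma}\delta^{\sigma_3}(I+O(k^{-2})),\qquad
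\psi=\frac1{\sqrt2\,k}+O(k^{-3}).
$$
Thus $X$ is the required solution, and $(X_1)_{21}=\delta^2(2^{-1/2}+O(N^{-1/2}))$. It remains to
note that $q(\infty)^2=(2+\sqrt3)^{2i\nu}=e^{i\theta_0}$. \qed

\section{The evolution of a jump}\label{sec.f}

\subsection{Rescaling}
Let $0<t\leq T$, and let $E$ range over a bounded subset of $I+\calB$. Let $L\in\bbC$, with
$\ell=\Re L$ large. Put
$$
\rho=\Bigl(\frac{\ell}{\sqrt2\,t}\Bigr)^{1/3},\qquad
N=t\rho^2=\frac{\ell}{\sqrt2\,\rho}=\Bigl(\frac{t\ell^2}2\Bigr)^{1/3}.
$$
Assume that $N\geq1$ and $\abs{\Im L}\leq\rho$. We substitute $y=-i\rho k$ into \eqref{d1}, and set
\begin{equation}
\gamma_1=\frac{i\Im L}{\sqrt2\,\rho},\qquad \gamma_3=\frac{\pi^2t}3\,\frac L\ell,\qquad
F=E\,e^{(\beta L-i\Theta)\sigma_1}.
\label{f1}
\end{equation}
Then $i\Theta=L(y^{-1}-\frac{\pi^2}3y^{-3})$, and so $\beta L-i\Theta=O(t\rho^{-2})$ for
$\abs{k}>1/2$. Hence
\begin{equation}
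F-I=O(\rho^{-1}),\qquad \rho^{-1}=t^{1/2}N^{-1/2}.
\label{f2}
\end{equation}
The matrix $G_{t,E,L}$ now has the form considered in Proposition~\ref{prp.e}. So, for large $N$,
the factorisation problem is solvable and
\begin{equation}
\calU[G_{t,E,L}]=i\rho\,e^{-2i\gamma_1+i\gamma_3/2}\,w_N(F,\gamma_1,\gamma_3).
\label{f3}
\end{equation}
The same substitution in Lemma~\ref{lma.c3} gives
\begin{equation}
\ell\,\Phi(t\ell^2)=i\rho\,w_N(I,0,0).
\label{f4}
\end{equation}
Since $\rho/(\sqrt2\ell)=(4t\ell^2)^{-1/3}$, formulas \eqref{f4} and \eqref{e1} imply \eqref{a6}
for large $\tau$. For bounded $\tau$ this estimate is trivial. Together with Lemma~\ref{lma.c3},
this proves Proposition~\ref{prp.b}.

\subsection{Proof of Theorem~\ref{thm.2}}
We may assume that $\zeta=\kappa=1$. Using the symmetry $u\mapsto\overline{u(-t,\overline z)}$, we
may also assume that $t\geq0$. We apply Proposition~\ref{prp.d} with $E=E(z)$ and $L=L(z)$, so
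that $\abs{\Im L}\leq\pi/2$. Fix a sufficiently large constant $N_1$.

1) Let $N\geq N_1$. Consider the function
$$
s\mapsto w_N\bigl(I+s(F-I),s\gamma_1,s\gamma_3\bigr)-2^{-1/2}e^{i\theta_0-3iN},\qquad
\abs{s}\leq2(T/t)^{1/2}.
$$
By \eqref{f1} and \eqref{f2}, in this disk the hypotheses of Proposition~\ref{prp.e} hold with a
fixed $m$. So this function is $O(N^{-1/2})$, and by Lemma~\ref{lma.c2} it is holomorphic. The
Schwarz lemma gives
$$
w_N(F,\gamma_1,\gamma_3)-w_N(I,0,0)=O(t^{1/2}N^{-1/2})=O(\rho^{-1}).
$$
Also, $\gamma_1=O(\rho^{-1})$ and $\gamma_3=\pi^2t/3+O(\rho^{-3})$. From \eqref{f3} and \eqref{f4}
we obtain
$$
\calU[G_{t,E,L}]=e^{i\pi^2t/6}\,\ell\,\Phi(t\ell^2)+O(1).
$$
In view of \eqref{d2}, this is \eqref{a7}.

2) Let $N\leq N_1$, so that $\tau=t\ell^2$ is bounded. On the circle $\abs{k}=1$,
$$
G_{t,E,L}(\ell k)=e^{i\tau k^2\sigma_3/2}e^{\sigma_1/k}+O(\ell^{-1}).
$$
By Lemma~\ref{lma.c3}, the main terms form a compact subset of the set $\calO$ of
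Lemma~\ref{lma.c2}. So for large $\ell$ the problem is solvable and
$\calU[G_{t,E,L}]=\ell\,(\Phi(\tau)+O(\ell^{-1}))$. Since $t=O(\ell^{-2})$, we again obtain
\eqref{a7}.

Finally, \eqref{a8} follows from \eqref{a7} and \eqref{a6}. \qed

\subsection{Proof of Theorem~\ref{thm.3}}
Fix $t>0$. Below, primes applied to $u$ and $E$ denote derivatives in $z$. We will estimate $u''$
on the circle $\abs{z}=1-1/n$.

1) First consider a jump with $\zeta=\kappa=1$. Put
$$
A(L)=i\Bigl(\frac L{4t}\Bigr)^{1/3}e^{i\vartheta(t,L)},\qquad
W(E,L)=e^{-i\pi^2t}\,\calU[G_{t,E,L}]-A(L).
$$
In the notation of \eqref{f1}, we have $L/\ell=1+\gamma_1/N$, and so
$3(tL^2/2)^{1/3}=3N+2\gamma_1+O(N^{-1})$. By \eqref{f3} and \eqref{e1}, it follows that
$W=O(\rho N^{-1/2})=O(1)$. This holds for $E$ in any given ball, for large $\ell$ and for
$\abs{\Im L}\leq\rho$. By Lemma~\ref{lma.c2}, $W$ is holomorphic in $(E,L)$. We apply Cauchy's
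estimates at the point $(E(z),L(z))$, using a ball of radius one in $E$ and a disk of radius
$c\ell^{1/3}$ in $L$. They show that the derivatives of $W$ of order at most two are bounded, and
that each differentiation in $L$ gains a factor $\ell^{-1/3}$.

Next, $\partial_L\vartheta=-(4t/L)^{1/3}$. So at $L=L(z)$,
$$
\partial_LA+\partial_L^2A=e^{i\vartheta(t,\ell)}+O(\ell^{-1/3}).
$$
By \eqref{d2}, $u(t,z)=A(L(z))+W(E(z),L(z))$ near $1$. Differentiating twice, we obtain
\begin{equation}
u''(t,z)=\frac{e^{i\vartheta(t,\ell)}+O(\ell^{-1/3})}{(1-z)^2}
+O\bigl(\norm{E'(z)}_\calB^2+\norm{E''(z)}_\calB\bigr).
\label{f5}
\end{equation}

2) Let $\abs{z}=1-1/n$. If $\abs{1-z}\leq n^{-1/2}$, then $\frac12\log n\leq\ell\leq\log n$, and the
numerator in \eqref{f5} equals
$$
e^{i\vartheta(t,\log n)}+O\bigl((\log n)^{-1/3}(1+\log(n\abs{1-z}))\bigr).
$$
The integral of $(1+\log(n\abs{1-z}))\abs{1-z}^{-2}$ over the circle is $O(n)$. The integral of
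$\abs{1-z}^{-2}$ over the part where $\abs{1-z}\geq n^{-1/2}$ is $O(n^{1/2})$. The last term in
\eqref{f5} is estimated by \eqref{d3}. After a rotation and a scaling, these estimates apply near
each $\zeta_j$.

On the open arcs between the jumps, $u_0$ is of class $C^{3/2}$. By Theorem~\ref{thm.1}, so is
$u(t)$. Hence $u''=O(n^{1/2})$ on our circle outside fixed neighbourhoods of the points $\zeta_j$.
Altogether,
$$
\int_{\abs{z}=1-1/n}\Bigl\lvert u''(t,z)-\sum_{j=1}^m
\frac{\kappa_je^{i\vartheta(\abs{\kappa_j}^2t,\log n)}}{(\zeta_j-z)^2}\Bigr\rvert\,\abs{dz}
=O\bigl(n(\log n)^{-1/3}\bigr).
$$
The coefficient of $z^{n-2}$ equals $n(n-1)\wh u(t,n)$ for $u''$, and it equals
$(n-1)\overline{\zeta_j}^{\,n}$ for $(\zeta_j-z)^{-2}$. The theorem now follows from Cauchy's
formula for this coefficient. \qed

\end{document}
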